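\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\P{{\mathbb P}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\hh{\hat h_f}
\def\hc{h_{\mathrm{crit}}}
\def\hF{h_{\mathrm{Fal}}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Crit}{Crit}

\title{Uniform Dynamical Cancellation of Rational Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Dynamical cancellation, uniform boundedness, varieties of general type, Bombieri--Lang conjecture, Arakelov inequality}
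\subjclass[2020]{37P45, 37P35, 14G05}

\begin{document}

\begin{abstract}
Bell, Matsuzawa and Satriano proved that for a rational function $f$ over a number field $K$ there is an $s$ such that $f^n(x)=f^n(y)$ implies $f^s(x)=f^s(y)$ for all $x,y\in\P^1(K)$. We show that the Bombieri--Lang conjecture allows $s$ to depend only on $\deg f$ and $[K:\Q]$. In particular it implies a uniform bound on the preperiods of rational preperiodic points. The geometric input is unconditional. Consider the moduli space of triples $(f,x,y)$ whose orbits first agree at time $n$, with the flexible Latt\`es maps and finitely many other conjugacy classes removed. We prove that every positive-dimensional subvariety of a given symmetric power of this space is of general type once $n$ is large. We also obtain uniform cancellation over complex function fields unconditionally.
\end{abstract}

\maketitle

\section{Introduction}

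Let $f$ be a surjective endomorphism of a projective variety $X$ over a number field $K$, and let $Y\subseteq X$ be a closed subvariety with $f(Y)\subseteq Y$. The Preimages Question \cite[Question 8.4(1)]{MMSZ} asks whether the increasing sets $f^{-n}(Y)(K)$ are eventually constant. The reason given in \cite{BMS} for expecting this is that the new components of $f^{-n}(Y)$ should become varieties of general type. Such varieties are predicted to have few rational points by the \emph{Bombieri--Lang conjecture}: if $V$ is a geometrically irreducible variety of general type and positive dimension over a number field $K$, then $V(K)$ is not Zariski dense in $V$.

When $Y$ is a diagonal, the question becomes one about cancellation. We say that $x$ and $y$ \emph{merge at time $n$} under $f$ if $f^n(x)=f^n(y)$ and $f^{n-1}(x)\neq f^{n-1}(y)$. On the projective line, merging times of rational points are bounded.

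\begin{thm}[{\cite[Theorem 1.3]{BMS}}]\label{thm:BMS}
Let $K$ be a number field and let $f\in K(z)$ be non-constant. There is an integer $s$, depending on $f$ and $K$, such that no two points of $\P^1(K)$ merge at a time greater than $s$.
\end{thm}

Zhong \cite{Zh1} determined exactly when such a statement holds, outside a finite set of pairs, for compositions drawn from a finite set of polynomials. The Preimages Question has also been answered on $\P^1\times\P^1$ \cite{MS} and on $(\P^1)^n$ \cite{Zh2}. In all these results the bound depends on the maps. In Theorem~\ref{thm:BMS}, for instance, it comes from a prime of good reduction, and the least such prime is unbounded as $f$ varies. Matsuzawa and Sano \cite{MS} ask how far this dependence can be removed, and remove it for endomorphisms of a fixed abelian variety. Our main theorem treats all rational functions of a given degree.

\begin{thm}\label{thm:main}
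Let $d\ge2$ and $D\ge 1$.
\begin{enumerate}
\item Assume the Bombieri--Lang conjecture. There is an integer $s=s(d,D)$ such that for every number field $K$ with $[K:\Q]\le D$, every $f\in K(z)$ of degree $d$, all $x,y\in\P^1(K)$ and all $n\ge0$,
\begin{equation}\label{eq:cancel}
f^n(x)=f^n(y)\quad\Longrightarrow\quad f^s(x)=f^s(y).
\end{equation}
\item Unconditionally, there is an integer $s=s(d,D)$ such that \eqref{eq:cancel} holds for every extension $K$ of $\C(t)$ of degree at most $D$, every non-isotrivial $f\in K(z)$ of degree $d$, and all $x,y\in\P^1(K)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:tails}
In either case of Theorem~\ref{thm:main}, every iterate of $f$ is at most $d^s$-to-one on $\P^1(K)$, and $f^s(x)$ is periodic for every preperiodic $x\in\P^1(K)$.
\end{cor}

The uniform boundedness conjecture of Morton and Silverman \cite{MoS} on $\P^1$ amounts to a bound on periods together with a bound on preperiods. By Corollary~\ref{cor:tails}, the second bound follows from the Bombieri--Lang conjecture, with no restriction on the period.

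Behind Theorem~\ref{thm:main} is an unconditional form of the general type heuristic. Suppose that $x,y$ merge at time $n\ge3$. Since $f$ is injective on its periodic points, we may assume that $f^{n-1}(x)$ is not periodic. Then $x,f(x),\dots,f^{n-1}(x)$ are distinct, and a unique change of coordinate sends the first three of them to $0,1,\infty$. Let $\Rat_d\subset\P^{2d+1}$ be the space of rational functions of degree $d$. Given a conjugation invariant closed set $\cE\subset\Rat_d$, we let $\cC_n\subset(\Rat_d\setminus\cE)\times\P^1$ be the locally closed set of pairs $(f,y)$ such that
\begin{itemize}
\item $f(0)=1$, $f(1)=\infty$, and $0,f(0),\dots,f^{n-1}(0)$ are distinct;
\item $0$ and $y$ merge at time $n$.
\end{itemize}

\begin{thm}\label{thm:geom}
For each $d\ge2$ there is a closed set $\cE\subset\Rat_d$, defined over $\Q$ and consisting of the flexible Latt\`es maps and finitely many further conjugacy classes, with the following property. For every $D\geq1$ and every $n\ge n_0(d,D)$, all positive-dimensional irreducible complex subvarieties of $\Sym^D\cC_n$ are of general type.
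\end{thm}

Some maps must be removed: for $z^d$, the lines $y=\zeta x$ with $\zeta$ a root of unity of order $d^n$ give rational curves for every $n$.

The method also applies to the uniform boundedness problem for iterated preimages \cite{FHI,Lev}, in families with any number of parameters. Let $M_d=\Rat_d/\mathrm{PGL}_2$, and write $[f]$ for the class of $f$.

\begin{thm}\label{thm:preim}
Assume the Bombieri--Lang conjecture. Let $T$ be a quasi-projective variety over a number field $K_0$, with morphisms $b\mapsto f_b\in\Rat_d$ and $b\mapsto a_b\in\P^1$. Suppose that $b\mapsto[f_b]$ has finite fibres and that no $f_b$ is a flexible Latt\`es map. Then for each $D$ the cardinality of
\[
\{x\in\P^1(K): f_b^n(x)=a_b\text{ for some }n\ge0\}
\]
is bounded as $K$ ranges over extensions of $K_0$ of degree at most $D$ and $b$ ranges over $T(K)$. In particular, the period of a $K$-rational superattracting cycle of a map $f\in K(z)$ of degree $d$ is bounded in terms of $d$ and $[K:\Q]$.
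\end{thm}

The closest earlier work is that of Ji and Xie \cite{JX}. Using bifurcation theory, they prove growth of genus and gonality for small curves in one-parameter families, and they obtain the bound of Theorem~\ref{thm:preim} for $\dim T=1$ unconditionally. For unicritical polynomials see \cite{FHI,DP,RZ}. Looper \cite{Loo} derived the Morton--Silverman conjecture for polynomials from the $abcd$ conjecture. Results analogous to Theorem~\ref{thm:geom} for level structures are due to Abramovich and V\'arilly-Alvarado \cite{AV} and to Brunebarbe \cite{Bru}.

Our proof combines two height inequalities over function fields. The first shows that if two orbits merge late, then their initial points have very small canonical height. The second shows that many points of small height force the field of definition to have a large cotangent sheaf. For the second we apply the Arakelov inequality to a hyperelliptic curve branched at a random subset of those points. Playing small points against an $abc$-type inequality is Looper's idea \cite{Loo}, and the Arakelov inequality serves a similar purpose for abelian varieties in \cite{LY}. Claims~\ref{cl:energy} and~\ref{cl:depth} are intersection-theoretic versions of the equidistribution estimates of \cite{Bak,FRL} and of DeMarco's formula for the Lyapunov exponent \cite{DeM}.

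\begin{rmk}
We do not bound the periods of arbitrary cycles, and we do not treat the cancellation conjecture in higher dimension. According to \cite{SU}, Alp\"oge announced a proof of the Bombieri--Lang conjecture in December 2026. We do not rely on this announcement and keep the conjecture as a hypothesis wherever it is used.
\end{rmk}

\section{Preliminary Lemmas}

By a \emph{polarized field} we mean the function field $F=\C(W)$ of a normal projective variety of dimension $k\ge1$, together with a finite morphism from $W$ to a projective space. Let $\Gamma\subset W$ be the preimage of a very general linear subspace of codimension $k-1$. For a finite extension $L/F$, let $W_L$ be the normalization of $W$ in $L$, and let $\Gamma_L$ be the preimage of $\Gamma$. By Bertini's theorem $\Gamma_L$ is a smooth connected curve. It avoids any given closed set of codimension two and meets any given reduced divisor transversally.

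\emph{All degrees, slopes and numbers of points on $\Gamma_L$ are divided by $[L:F]$.} The height $h(P)$ of $P\in\P^r(L)$ is the degree of the induced map $\Gamma_L\to\P^r$. If $P$ lies in a quasi-projective variety $U$, we let $N_U(P)$ be the number of points of $\Gamma_L$ that are not mapped into $U$. Finally we put
\[
\mu(L)=\max\bigl\{0,\ \mu_{\max}(\Omega_{W_L}|_{\Gamma_L})\bigr\},
\]
where $\mu_{\max}$ is the largest slope of a subbundle. Note that $\mu(\C(t))=0$. The letter $C$ denotes positive constants which may change from line to line, and which never depend on $F$ or $L$.

\begin{lem}\label{lem:funct}
Let $\Phi:U\to V$ be a morphism between locally closed subsets of complex projective spaces. There is a constant $C$ such that $h(\Phi(P))\le Ch(P)$ and $N_U(P)\le Ch(P)$ for all $P\in U(L)$. If $\Phi$ has finite fibres, we may also arrange that $h(P)\le Ch(\Phi(P))$.
\end{lem}

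\begin{proof}
By Noetherian induction it suffices to treat the points of a dense open subset of a given irreducible closed subset of $U$. On a small enough such set, $\Phi$ is given by fixed forms of a common degree, and some fixed form vanishes on $\overline U\setminus U$ but not at $P$. If the fibres are finite, each affine coordinate of $P$ is also a root of a nonzero polynomial whose coefficients are fixed forms of a common degree in $\Phi(P)$. These three facts give the three bounds.
\end{proof}

Let $L'/L$ be a finite extension and let $\pi:W_{L'}\to W_L$ be the induced map. Let $B\subset W_L$ be a reduced divisor containing the branch divisor, with reduced preimage $B'$. Along $\Gamma_{L'}$ we have
\[
\Omega_{W_{L'}}\subseteq\Omega_{W_{L'}}(\log B')=\pi^*\Omega_{W_L}(\log B)\subseteq\pi^*\bigl(\Omega_{W_L}(B)\bigr).
\]
Finite pullback preserves semistability in characteristic zero, so
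\begin{equation}\label{eq:log}
\mu_{\max}\bigl(\Omega_{W_{L'}}(\log B')|_{\Gamma_{L'}}\bigr)\le\mu(L)+B\cdot\Gamma_L .
\end{equation}

\begin{lem}\label{lem:disc}
If $P\in\P^r(L)$ generates $L$ over $F$ and $[L:F]\le D$, then $\mu(L)\le\mu(F)+2D^2h(P)$.
\end{lem}

\begin{proof}
Put $e=[L:F]$. A general $\C$-linear combination $\alpha$ of the affine coordinates of $P$ generates $L$ and has $h(\alpha)\le h(P)$. By Gauss's lemma its minimal polynomial, viewed as a binary form of degree $e$, has height $eh(\alpha)$. The discriminant has degree $2e-2$ in the coefficients and vanishes along the branch divisor $B$. Hence $B\cdot\Gamma\le(2e-2)e\,h(P)$, and \eqref{eq:log} applies.
\end{proof}

For an abelian variety over $L$, let $\hF$ denote its stable Faltings height. This is the degree of the Hodge bundle of a semi-abelian model over $\Gamma_{L'}$, for a large enough extension $L'$. The next lemma is a version of the Arakelov inequality \cite{Fal}.

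\begin{lem}\label{lem:arak}
Let $\cA\to U$ be a principally polarized abelian scheme of relative dimension $g$ over a complex quasi-projective variety. Then
\[
\hF(\cA_P)\le g\,\bigl(\mu(L)+N_U(P)\bigr)\qquad\text{for all }P\in U(L).
\]
\end{lem}

\begin{proof}
Let $B$ be the union of the prime divisors of $W_L$ at whose generic point $P$ is not a morphism to $U$. Then $B\cdot\Gamma_L=N_U(P)$. The field $L'=L(\cA_P[3])$ is unramified outside $B$, and $\cA_P$ extends to a semi-abelian scheme outside a subset of $W_{L'}$ of codimension two. Let $E$ be the restriction of its Hodge bundle to $\Gamma_{L'}$. The Gauss--Manin connection has logarithmic poles along $B'$, so it induces a map
\[
\theta:E\longrightarrow E^\vee\otimes\Omega_{W_{L'}}(\log B')|_{\Gamma_{L'}} .
\]
Composing $\theta$ with restriction of forms to $\Gamma_{L'}$ gives the Higgs field on $E\oplus E^\vee$ of a polarized variation of Hodge structure with unipotent local monodromy. By \cite{Sim}, every subbundle invariant under this Higgs field has degree at most $0$. This applies to all subbundles of $E^\vee$, and to all subbundles of $E$ killed by $\theta$.

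Let $E'\subseteq E$ be a semistable subbundle of slope $\mu_{\max}(E)$. If $\theta(E')=0$, then $\mu_{\max}(E)\le0$. Otherwise $\mu_{\max}(E)$ is at most the largest slope of the target of $\theta$. That slope is at most $\mu(L)+N_U(P)$, by \eqref{eq:log} and the inequality $\mu_{\max}(E^\vee)\le0$. Since $\deg E\le g\,\mu_{\max}(E)$, the lemma follows.
\end{proof}

We now pass from height inequalities to birational geometry.

\begin{lem}\label{lem:gt}
Let $U\subset\P^r$ be locally closed. Suppose that $h(P)\le\mu(F)$ for every polarized field $F$, every extension $L/F$ of degree at most $D$, and every $P\in U(L)$. Then for $e\le D$ every positive-dimensional irreducible subvariety $V$ of $\Sym^eU$ is of general type. If moreover $U$ is defined over a number field and the Bombieri--Lang conjecture holds, then $U$ has only finitely many points of degree at most $D$ over that field.
\end{lem}

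\begin{proof}
Chow forms give an injective morphism from $\Sym^eU$ to a projective space. An $F$-point of $\Sym^eU$ is a sum of closed points of total degree $e$. By Gauss's lemma and the hypothesis, its Chow form has height at most $D\mu(F)$. Taking $F=\C(t)$ shows that $V$ is not uniruled.

Put $k=\dim V$ and $\epsilon=1/(2kD)$. Let $V'$ be a smooth projective model of $V$ on which the Chow map is a morphism, and let $M$ be the pullback of $\mathcal O(1)$. Then $M$ is big and base point free. Since $V'$ is not uniruled, $K_{V'}$ is pseudo-effective \cite{BDPP}, so $K_{V'}+\epsilon M$ is big. Choose a klt boundary $\Q$-linearly equivalent to $\epsilon M$. By \cite[Theorem 1.2]{BCHM} the resulting pair has a log canonical model $W$. After replacing $V'$ by a higher model, we therefore have a birational morphism $\rho:V'\to W$ and
\begin{equation}\label{eq:zar}
K_{V'}+\epsilon M\sim_\Q A+E,
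\end{equation}
where $A$ is the pullback of an ample $\Q$-divisor on $W$, and $E$ is effective and $\rho$-exceptional.

Polarize $F=\C(W)$ by a sufficiently large and divisible multiple of this ample divisor. Miyaoka's theorem \cite{Miy} says that the cotangent sheaf of a non-uniruled normal projective variety is nef on a general complete intersection curve of large degree. Hence $\mu(F)\le K_W\cdot\Gamma$. The curve $\Gamma$ lifts to $V'$, where it misses the exceptional locus and has class proportional to $A^{k-1}$. Applying the first paragraph to the generic point of $V$ gives $M\cdot A^{k-1}\le D\,K_{V'}\cdot A^{k-1}$. With \eqref{eq:zar} this yields
\[
A^k=(K_{V'}+\epsilon M)\cdot A^{k-1}\ge\tfrac1D\,M\cdot A^{k-1}>k\epsilon\,M\cdot A^{k-1}.
\]
By Siu's criterion \cite[Theorem 2.2.15]{Laz}, $A-\epsilon M$ is big. So $K_{V'}\sim_\Q(A-\epsilon M)+E$ is big.

For the last assertion, a point of degree $e$ on $U$ gives a rational point of $\Sym^eU$. The components of the Zariski closure of the set of rational points are geometrically irreducible and have dense rational points. Under the conjecture they must therefore be points.
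\end{proof}

For $f\in\Rat_d(L)$, let $h(f)$ be its height in $\P^{2d+1}$, and let $h([f])$ be the height of $[f]$ in a fixed projective embedding of $M_d$ over $\Q$. The resultant has degree $2d$ in the coefficients. Hence $f$ has bad reduction at no more than $2d\,h(f)$ points of $\Gamma_L$, and $|h(f(x))-d\,h(x)|\le2d\,h(f)$ for all $x$. Define
\[
\hh(x)=\lim_{j\to\infty}d^{-j}h(f^j(x)),\qquad \hc(f)=\sum_{c\in\Crit f}\hh(c),
\]
where critical points are counted with multiplicity. With $C$ depending only on $d$, we have
\begin{equation}\label{eq:can}
|\hh(x)-h(x)|\le Ch(f),\qquad\hc(f)\le Ch(f).
\end{equation}
We recall that the flexible Latt\`es maps form a closed subset of $\Rat_d$, whose image in $M_d$ has dimension at most one; see \cite{Mil}.

\begin{lem}\label{lem:ingram}
There is a constant $C=C(d)$ such that the following hold whenever $f\in\Rat_d(L)$ is not a flexible Latt\`es map.
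\begin{enumerate}
\item We have $h([f])\le C\hc(f)$.
\item If $f(0)=1$ and $f(1)=\infty$, then $h(f)\le C\bigl(\hc(f)+\hh(0)\bigr)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $[f]$ is non-constant on $\Gamma_L$ and that the critical points are defined over $L$. Ingram \cite[Theorem 1]{Ing} proved that there are $c_1,c_2>0$ such that $c_1h([g])-c_2\le\hc(g)$ for all non-Latt\`es $g\in\Rat_d(\overline\Q)$, where the heights are now arithmetic ones.

Suppose first that the curve $\Gamma_L$ and the restriction of $f$ to it are defined over $\overline\Q$. Apply Ingram's inequality to the specializations $f_t$, of which only finitely many are Latt\`es maps. Divide by the height of $t$ and let that height tend to infinity. By the specialization theorem \cite[Theorem 4.1]{CS}, we get $c_1h([f])\le\hc(f)$.

In general, spread out the curve, the map and its critical points over a $\overline\Q$-variety, and fix $j$. A general specialization to $\overline\Q$ is not a flexible Latt\`es map, and it preserves $h(f)$, $h([f])$ and each $h(f^j(c))$. By \eqref{eq:can} it changes $\hc(f)$ by at most $Cd^{-j}h(f)$. Now let $j\to\infty$.

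(2) By Noetherian induction there are finitely many locally closed subsets of $\Rat_d$, each with finite fibres over $M_d$, whose images cover $M_d$. By Lemma~\ref{lem:funct}, over a finite extension we can write $f=\psi^{-1}\circ g\circ\psi$ with $h(g)\le Ch([f])$. The M\"obius map $\psi$ sends $0,1,\infty$ to three consecutive points of a $g$-orbit, the first of which has canonical height $\hh(0)$. So \eqref{eq:can} gives $h(\psi)\le C(h(g)+\hh(0))$. Since $h(f)\le h(g)+Ch(\psi)$, the claim follows from (1).
\end{proof}

For $f\in\Rat_d(\C)$, let $Y_n(f)\subset\P^1\times\P^1$ be the locally closed curve of pairs that merge at time $n$. The genus of a curve always means its geometric genus.

\begin{lem}\label{lem:genus}
If $f\in\Rat_d(\C)$ has a critical point $c$ with infinite orbit, then for all large $n$ every component of $Y_n(f)$ has genus at least $2$.
\end{lem}

\begin{proof}
Choose $j\geq1$ so large that $w=f^{j-1}(c)$ is not critical, and lies in the forward orbit of every critical point whose orbit meets that of $c$. Let $n\ge j+2$. Let $Y$ be the smooth projective model of a component of $Y_n(f)$, with projections $x,y:Y\to\P^1$. As $f^n\circ x=f^n\circ y$, both projections have the same degree $\delta\ge1$.

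Let $Q\in Y$ be a point where $f^{n-j}\circ x$ takes the value $c$, with multiplicity $e_Q$. Then $f^{n-1}(x(Q))=w$ and $f^n(y(Q))=f(w)$, so the orbit of $y(Q)$ is infinite. Suppose that this orbit contains a critical point. Then it contains $w$, and since it has no repetitions, $f^{n-1}(y(Q))=w$. But $f$ is injective near $w$, so $f^{n-1}\circ x=f^{n-1}\circ y$ near $Q$, and hence on all of $Y$. This contradicts the definition of $Y_n(f)$.

Thus $f^n$ is unramified at $y(Q)$. The local degree of $y$ at $Q$ therefore equals that of $f^n\circ x$, which is at least $2e_Q$. The numbers $e_Q$ add up to $d^{n-j}\delta$. By the Riemann--Hurwitz formula for $y$,
\[
2g(Y)-2\ge-2\delta+\sum_Q(2e_Q-1)\ge(d^{n-j}-2)\delta>0.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:E}
There are an integer $n_1=n_1(d)$ and a closed set $\cE\subset\Rat_d$, defined over $\Q$ and consisting of the flexible Latt\`es maps and finitely many further conjugacy classes, such that for $f\notin\cE$ every component of $Y_{n_1}(f)$ has genus at least $2$.
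\end{lem}

\begin{proof}
Let $\cG_n$ be the set of $f$ for which $Y_n(f)$ has a component of genus at most $1$. This set is constructible, and it is stable under conjugation and under $\mathrm{Aut}(\C)$. The finite map $(f,f)$ sends $Y_{n+1}(f)$ to $Y_n(f)$, so $\cG_{n+1}\subseteq\cG_n$. Hence the closures $\overline{\cG_n}$ equal a fixed closed set $\cG$ for all $n\ge n_1$.

A very general point of a component of $\cG$ lies in every $\cG_n$, so it is postcritically finite by Lemma~\ref{lem:genus}. By Thurston's rigidity theorem \cite{DH}, the postcritically finite maps that are not flexible Latt\`es maps form countably many conjugacy classes. So each component of $\cG$ is a single conjugacy class or consists of flexible Latt\`es maps. Let $\cE$ be the union of $\cG$ and the set of flexible Latt\`es maps.
\end{proof}

From now on $\cE$ and $n_1$ are as in Lemma~\ref{lem:E}.

\section{Proof of Theorem \ref{thm:geom}}

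We will check that $\cC_n$ satisfies the hypothesis of Lemma~\ref{lem:gt}. In Subsections~\ref{ss:small} and~\ref{ss:merge}, the constants $C$ depend only on $d$.

\subsection{Points of small canonical height}\label{ss:small}

The point of the next inequality is that the coefficient of $h(f)$ does not depend on $m$.

\begin{prop}\label{prop:small}
For each $m\ge1$ there is a constant $C_m=C_m(d)$ with the following property. If $f\in\Rat_d(L)$ and $S\subset\P^1(L)$ is a set of $\nu=d^{12m+6}$ points, then
\[
m\,\hc(f)\le8\mu(L)+Ch(f)+C_m\max_{x\in S}\hh(x).
\]
\end{prop}

All the terms scale in the same way, so we may take $L$ itself as the polarized field and write $\Gamma=\Gamma_L$. Put $h=h(f)$ and $j_0=4m+2$, so that $\nu=d^{3j_0}$. If some $x\in S$ has $\hh(x)>d^{-j_0}h$, the inequality follows from \eqref{eq:can} with $C_m=Cm\,d^{j_0}$. We therefore assume that
\begin{equation}\label{eq:smallS}
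\hh(x)\le d^{-j_0}h\qquad\text{for all }x\in S.
\end{equation}

We work on the surface $X=\Gamma\times\P^1$, and let $\xi$ range over its points, including infinitely near points. Each $x\in S$ defines a section of $X\to\Gamma$. Let $\sigma_\xi$ be the proportion of these $\nu$ sections that pass through $\xi$.

The iterate $f^j$ defines a rational map $X\dashrightarrow\P^1$, that is, a pencil without fixed components. Its members have degree $d^j$ on the fibres of $X\to\Gamma$, and degree $h(f^j)\le d^jh$ on the constant sections. Let $\cB_j$ be the finite set of base points of this pencil. These lie over points of bad reduction of $f$. For $\xi\in\cB_j$, let $d^j\beta_{j,\xi}$ be the multiplicity at $\xi$ of a general member, so that $\beta_{j,\xi}\ge d^{-j}$.

Put $\eta_j=d^{-j}h(f^j)\le h$, and let $\bar h$ be the average of $h(x)$ over $S$. We compute three kinds of intersection numbers by blowing up: those of two members of the pencil, of a member with a section, and of two distinct sections. This gives
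\begin{align}
\sum_{\xi\in\cB_j}\beta_{j,\xi}^2&=2\eta_j,\label{eq:bb}\\
\sum_{\xi\in\cB_j}\beta_{j,\xi}\,\sigma_\xi&=\bar h+\eta_j-\frac1\nu\sum_{x\in S}d^{-j}h(f^j(x)),\label{eq:bs}\\
\sum_{\xi}\sigma_\xi\Bigl(\sigma_\xi-\frac1\nu\Bigr)&=\frac1{\nu^2}\sum_{x\ne x'}\bigl(h(x)+h(x')\bigr)\le2\bar h.\label{eq:ss}
\end{align}
In \eqref{eq:bs} we used that, once the base points are blown up, a general member meets the section $x$ with intersection number $h(f^j(x))$. Every term on the left of \eqref{eq:ss} is nonnegative. From \eqref{eq:bb} we also get
\begin{equation}\label{eq:card}
\#\cB_j\le2d^{2j}h.
\end{equation}

\begin{claim}\label{cl:energy}
For $1\le j\le j_0$ we have
\[
\sum_{\xi\in\cB_j}(\sigma_\xi-\beta_{j,\xi})^2+\sum_{\xi\notin\cB_j}\sigma_\xi\Bigl(\sigma_\xi-\frac1\nu\Bigr)\le Cd^{-j}h.
\]
\end{claim}

\begin{proof}
Expand the square and apply \eqref{eq:bb}--\eqref{eq:ss}. The terms $\bar h$ and $\eta_j$ cancel, and the left side is at most
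\[
\frac{\#\cB_j}{\nu}+\frac2\nu\sum_{x\in S}d^{-j}h(f^j(x)).
\]
The first term is at most $2d^{-j}h$ by \eqref{eq:card}. For the second, \eqref{eq:can} and \eqref{eq:smallS} give $d^{-j}h(f^j(x))\le\hh(x)+Cd^{-j}h\le Cd^{-j}h$.
\end{proof}

\begin{claim}\label{cl:depth}
The sum $\Lambda=\sum_{\xi\in\cB_m}\beta_{m,\xi}$ satisfies $\Lambda\ge m\,\hc(f)-Ch$.
\end{claim}

\begin{proof}
Let $\widetilde X\to X$ be the blow-up of $\cB_m$, and let $A$ be a general fibre of the morphism $\widetilde X\to\P^1$ given by $f^m$. Then $A$ is nef and $A^2=0$. The formula for the canonical class of a blow-up gives
\[
K_{\widetilde X/\Gamma}\cdot A=d^m\Lambda-2h(f^m)\le d^m\Lambda.
\]
The ramification divisor of the generically finite morphism $\widetilde X\to\Gamma\times\P^1$ given by $f^m$ is effective and has class $K_{\widetilde X/\Gamma}+2A$. Its horizontal part is the closure of $\Crit(f^m)=\sum_{i=0}^{m-1}(f^i)^*\Crit f$. Intersecting it with $A$ and using \eqref{eq:can}, we get
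\[
d^m\Lambda\ge\sum_{i=0}^{m-1}d^i\sum_{c\in\Crit f}h(f^{m-i}(c))\ge\sum_{i=0}^{m-1}\bigl(d^m\hc(f)-Cd^ih\bigr).
\]
Dividing by $d^m$ proves the claim.
\end{proof}

Since $\#\cB_m\le d^m\Lambda$, Claim~\ref{cl:energy} and the Cauchy--Schwarz inequality give
\[
\sum_{\xi\in\cB_m}|\sigma_\xi-\beta_{m,\xi}|\le\sqrt{C\Lambda h}\le\tfrac12\Lambda+Ch.
\]
Claim~\ref{cl:energy} and \eqref{eq:bb} also give $\sum_{\xi\in\cB_m}\sigma_\xi^2\le Ch$. Together with Claim~\ref{cl:depth}, these two estimates yield
\begin{equation}\label{eq:spread}
\sum_{\xi\in\cB_m}\sigma_\xi(1-\sigma_\xi)\ge\frac m2\,\hc(f)-Ch.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Put $q=2d^{2m}$, and note that $q^2\le d^{j_0}$. The space $M_{0,q}$ of $q$ distinct ordered points on $\P^1$ up to automorphism has coordinates $a_1,\dots,a_{q-3}$. It carries the family of hyperelliptic curves
\[
w^2=z(z-1)\prod_{i=1}^{q-3}(z-a_i)
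\]
of genus $q/2-1$. Let $\cA\to M_{0,q}$ be its Jacobian. Choose $q$ distinct elements of $S$ uniformly at random, and let $P\in M_{0,q}(L)$ be the point they define. Write $N(P)=N_{M_{0,q}}(P)$, and write $\mathbb E$ for expectation. By Lemma~\ref{lem:arak},
\begin{equation}\label{eq:arakE}
\mathbb E\,\hF(\cA_P)\le\frac q2\bigl(\mu(L)+\mathbb E\,N(P)\bigr).
\end{equation}
We estimate both expectations. Let $k_\xi$ be the number of chosen sections that pass through $\xi$.

A point of $\Gamma$ counts towards $N(P)$ only if two chosen sections meet above it. At most $2dh$ such points are points of bad reduction of $f$. Above any other, the sections meet at some $\xi\notin\cB_{j_0}$. Since $\mathbb E\binom{k_\xi}{2}=\binom q2\frac{\nu}{\nu-1}\sigma_\xi(\sigma_\xi-\frac1\nu)$, Claim~\ref{cl:energy} gives
\begin{equation}\label{eq:EN}
\mathbb E\,N(P)\le2dh+Cq^2d^{-j_0}h\le Ch.
\end{equation}

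For the Faltings height we use the Cornalba--Harris formula \cite[Proposition 4.7]{CH}. Pulled back to $\overline M_{0,q}$, it says that the Hodge class is a linear combination of the boundary divisors. A divisor that separates $k$ marked points from the other $q-k$ has coefficient
\[
\frac{k(q-k)}{8(q-1)}\quad\text{if $k$ is even},\qquad\frac{(k-1)(q-k-1)}{8(q-1)}\quad\text{if $k$ is odd}.
\]
Now blow up all the points $\xi$ with $k_\xi\ge2$. A section passes only through smooth points of the fibres, so the result is a smooth surface with reduced nodal fibres, on which the chosen sections are disjoint. Each blown-up point $\xi$ contributes one node, which separates the $k_\xi$ sections through $\xi$ from the others. Hence, for the map $\Gamma\to\overline M_{0,q}$, each $\xi$ with $2\le k_\xi\le q-2$ contributes $1$ to the intersection with the corresponding boundary divisor, and there are no other contributions.

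The expression $(k-1)(q-k-1)=k(q-k)-(q-1)$ is at most $0$ when $k\in\{0,1,q-1,q\}$. It follows that
\[
\hF(\cA_P)\ge\sum_{\xi\in\cB_m}\Bigl(\frac{k_\xi(q-k_\xi)}{8(q-1)}-\frac18\Bigr).
\]
We have $\mathbb E\,k_\xi(q-k_\xi)=q(q-1)\frac{\nu}{\nu-1}\sigma_\xi(1-\sigma_\xi)$, and $\#\cB_m\le qh$ by \eqref{eq:card}. So \eqref{eq:spread} gives
\[
\mathbb E\,\hF(\cA_P)\ge\frac q8\Bigl(\frac m2\,\hc(f)-Ch\Bigr).
\]
Comparing this with \eqref{eq:arakE} and \eqref{eq:EN}, we obtain $m\,\hc(f)\le8\mu(L)+Ch$.
\end{proof}

\subsection{The height of a merging pair}\label{ss:merge}

This step is Parshin's proof of the geometric Mordell conjecture, carried out in families.

\begin{prop}\label{prop:merge}
Let $f\in(\Rat_d\setminus\cE)(L)$, and suppose that $u,v\in\P^1(L)$ merge at time $n_1$. Then $\hh(u)\le C\bigl(\mu(L)+h(f)\bigr)$.
\end{prop}

\begin{proof}
By \eqref{eq:can} it suffices to bound $h(u)$. The triples $(f,u,v)$ in question form a locally closed subset of $\Rat_d\times\P^1\times\P^1$. By Noetherian induction it is enough to prove the bound on a dense open subset of each irreducible closed subset $V$ of it. If $V$ is generically finite over its image in $\Rat_d$, this follows from Lemma~\ref{lem:funct}.

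Otherwise, the general fibres of $V$ over its image are unions of components of the curves $Y_{n_1}(f)$. By Lemma~\ref{lem:E} and Stein factorization, a dense open subset of $V$ is then an open subset of a smooth projective family $Y\to T$ of connected curves of genus at least $2$. Here $T$ is a variety with finite fibres over $\Rat_d$, and we may shrink it.

The Kodaira--Parshin construction \cite{Par} gives a finite \'etale cover of the generic fibre of $Y\to T$, carrying a smooth projective family of curves that is non-isotrivial over each geometric component. Take the Weil restriction of its Jacobian along the cover. After shrinking $T$, we obtain a principally polarized abelian scheme $\cA\to Y$, of relative dimension $g$ say, whose moduli map is non-constant on every fibre of $Y\to T$. Thus the map $Y\to A_g\times T$ has finite fibres, where $A_g$ is the coarse moduli space.

Embed $A_g$ in a projective space by Siegel modular forms of large weight. The height of a moduli point is then a fixed multiple of the stable Faltings height \cite[Chapter V]{FC}. Let $P\in Y(L)$ correspond to $(f,u,v)$, and let $b\in T(L)$ be its image. Since $Y\to T$ is proper, Lemma~\ref{lem:funct} gives
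\[
N_Y(P)=N_T(b)\le Ch(b)\le Ch(f),\qquad h(u)\le C\bigl(\hF(\cA_P)+h(b)\bigr).
\]
Lemma~\ref{lem:arak} completes the proof.
\end{proof}

\subsection{Conclusion of the proof}

We give $\cC_n\subset\P^{2d+1}\times\P^1$ the Segre embedding. Theorem~\ref{thm:geom} follows from Lemma~\ref{lem:gt} and the next proposition.

\begin{prop}\label{prop:key}
There is an integer $n_0=n_0(d,D)$ such that for $n\ge n_0$, every extension $L$ of degree at most $D$ of a polarized field $F$, and every $(f,y)\in\cC_n(L)$, we have $h(f)+h(y)\le\mu(F)$.
\end{prop}

\begin{proof}
Here the constants depend only on $d$ and $D$, and on $m$ when they carry that subscript. Put $H=h(f)+h(y)$ and $\mu=\mu(F)$. We may assume that $(f,y)$ generates $L$. Then Lemma~\ref{lem:disc} gives
\begin{equation}\label{eq:muL}
\mu(L)\le\mu+CH.
\end{equation}
For $n\ge n_1$, the points $f^{n-n_1}(0)$ and $f^{n-n_1}(y)$ merge at time $n_1$. By Proposition~\ref{prop:merge},
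\begin{equation}\label{eq:tiny}
\hh(y)=\hh(0)=d^{n_1-n}\,\hh\bigl(f^{n-n_1}(0)\bigr)\le Cd^{-n}(\mu+H).
\end{equation}
By Lemma~\ref{lem:ingram}(2) and \eqref{eq:can},
\begin{equation}\label{eq:H}
H\le C\bigl(\hc(f)+\hh(0)\bigr).
\end{equation}

Let $m\ge1$ and $n\ge\nu=d^{12m+6}$. The points $0,f(0),\dots,f^{\nu-1}(0)$ are distinct and have canonical height at most $d^\nu\hh(0)$. Apply Proposition~\ref{prop:small} to them, and use \eqref{eq:muL}, \eqref{eq:tiny} and \eqref{eq:H}. We get
\[
mH\le\bigl(C'+C'_m\,d^{-n}\bigr)(\mu+H),
\]
where $C'$ is independent of $m$ and $n$, and $C'_m$ is independent of $n$. Fix $m\ge4C'$. Then choose $n_0\ge\max\{\nu,n_1\}$ with $C'_m\,d^{-n_0}\le C'$. For $n\ge n_0$ we obtain $2H\le\mu+H$, as required.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

We must bound the time at which two points of $\P^1(K)$ can merge. Suppose that $f\notin\cE$ and that $x,y$ merge at a time $n\ge n_0$. Then $f^{n-n_0}(x)$ and $f^{n-n_0}(y)$ merge at time $n_0$. After possibly exchanging them, and changing the coordinate over $K$, we obtain a point of $\cC_{n_0}(K)$.

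In the situation of part (2), Proposition~\ref{prop:key} with $F=\C(t)$ shows that this point has height $0$. So $f$ is isotrivial, which is excluded. Moreover, a non-isotrivial map in $\cE$ is a flexible Latt\`es map.

In the situation of part (1), Proposition~\ref{prop:key} and Lemma~\ref{lem:gt} show that $\cC_{n_0}$ has only finitely many points of degree at most $D$ over $\Q$. So $f$ is conjugate to a member of a finite subset of $\Rat_d(\overline\Q)$ that depends only on $d$ and $D$. We enlarge this subset so that it meets each of the finitely many further conjugacy classes in $\cE$.

Two cases remain.

\subsection{Case 1: $f$ is a flexible Latt\`es map}

There are an elliptic curve $E$, a double cover $\pi:E\to\P^1$ with $\pi(P)=\pi(-P)$, an integer $\ell$ with $\ell^2=d$, and a point $\tau\in E[2]$, such that $f(\pi(P))=\pi(\ell P+\tau)$; see \cite{Mil}. The four branch points of $\pi$ form the postcritical set of $f$. Hence $E$, $\pi$, and lifts $P,Q$ of $x,y$ are all defined over an extension $K'$ of $K$ of absolutely bounded degree. The equality $f^n(x)=f^n(y)$ holds if and only if $\ell^n(P-Q)=0$ or $\ell^n(P+Q)=0$.

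The orders of the torsion points of $E(K')$ are bounded in terms of $D$. In part (1) this is Merel's theorem \cite{Mer}. In part (2) the curve $E$ is non-isotrivial, and the bound follows because the gonality of $X_1(N)$ tends to infinity with $N$ \cite{Abr}. So a point of $E(K')$ that is killed by a power of $\ell$ is killed by a bounded power of $\ell$. This bounds the merging time and completes the proof of part (2).

\subsection{Case 2: $K$ is a number field and $f$ is conjugate to a fixed map $g$}

Fix three periodic points of $g$. The conjugating map is determined by the three corresponding periodic points of $f$, and these have bounded degree over $K$. It is therefore enough to bound the merging times under $g$ of algebraic points of bounded degree. The proof of Theorem~\ref{thm:BMS} in \cite{BMS} does this, and we recall it.

Choose a prime of good reduction of $g$, lying over $p$. Since $\Q_p$ has only finitely many extensions of each degree, all the points in question lie in $\P^1(K_1)$ for a single finite extension $K_1$ of $\Q_p$. Replace $g$ by an iterate whose reduction acts idempotently on the points over the residue field of $K_1$. If $x$ and $y$ merge, then $g(x)$ and $g(y)$ lie in the same residue disc, and $g$ maps this disc to itself.

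If the reduction of $g$ is unramified at the corresponding point, then $g$ is injective on the disc. Otherwise $g$ is a uniform contraction on the $K_1$-points of the disc, and so it has a fixed point there. By \cite[Proposition 3.3]{RL}, near this point $g$ is analytically conjugate, over a finite extension $K_2$ of $K_1$, to $\lambda z$ with $\lambda\ne0$ or to $z^r$ with $r\ge2$. A bounded number of iterations brings $x$ and $y$ into this neighbourhood. The map $\lambda z$ is injective, and merging times under $z^r$ are bounded because $K_2$ contains only finitely many roots of unity. This completes the proof of Theorem~\ref{thm:main}.\qed

\begin{proof}[Proof of Corollary \ref{cor:tails}]
By \eqref{eq:cancel}, each fibre of $f^n$ on $\P^1(K)$ lies in a fibre of $f^s$. If $x\in\P^1(K)$ is preperiodic, then its cycle contains a point $y$ with $f^n(y)=f^n(x)$ for some $n$. Hence $f^s(x)=f^s(y)$, which is periodic.
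\end{proof}

\begin{rmk}
Without any conjecture, we obtain an integer $N=N(d,D)$ such that, for each $f$ as in part (1), only finitely many pairs of $K$-points merge after time $N$. For $f\in\cE$ this follows from Cases 1 and 2. For $f\notin\cE$, the set $Y_{n_1}(f)(K)$ is finite by Faltings's theorem, and its iterated preimages have bounded height. The Bombieri--Lang conjecture is needed only to remove this finite exceptional set.
\end{rmk}

\section{Bounding Rational Preimages in Families}

Proposition~\ref{prop:small} also controls the backward orbit of a marked point.

\begin{proof}[Proof of Theorem \ref{thm:preim}]
Fix a projective embedding of $T$. Let $T_n\subset T\times\P^1$ be the locally closed set of pairs $(b,x)$ such that $f_b^n(x)=a_b$ and the points $x,f_b(x),\dots,f_b^n(x)$ are distinct. We check that $T_n$ satisfies the hypothesis of Lemma~\ref{lem:gt} for large $n$. The constants may now depend on the family and on $D$.

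Let $(b,x)\in T_n(L)$ generate an extension $L/F$ of degree at most $D$. Put $f=f_b$ and $H=h(b)+h(x)$. By Lemma~\ref{lem:funct} and \eqref{eq:can},
\[
h(f)\le Ch(b),\qquad\hh(x)=d^{-n}\hh(a_b)\le Cd^{-n}h(b).
\]
In particular $H\le Ch(b)$. Lemmas~\ref{lem:funct} and~\ref{lem:ingram}(1) then give $H\le Ch([f])\le C\hc(f)$. For $n\ge d^{12m+6}$, apply Proposition~\ref{prop:small} to the first $d^{12m+6}$ points of the orbit of $x$, and use Lemma~\ref{lem:disc}. We get
\[
mH\le\bigl(C'+C'_m\,d^{-n}\bigr)\bigl(\mu(F)+H\bigr).
\]
As in the proof of Proposition~\ref{prop:key}, this gives $H\le\mu(F)$ for all large $n$.

Fix such an $n$. By Lemma~\ref{lem:gt}, $T_n$ has only finitely many points of degree at most $D$ over $K_0$. If $b\in T(K)$ is not the image of one of them, then every $K$-rational iterated preimage of $a_b$ reaches $a_b$ in fewer than $n$ steps, so there are at most $d^n$ such preimages. For each of the finitely many remaining $b$, the iterated preimages of $a_b$ have bounded height, and Northcott's theorem applies.

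For the last assertion, consider a $K$-rational superattracting cycle of period at least $3$. After a change of coordinate over $K$, it contains $0\mapsto1\mapsto\infty$, with $0$ a critical point. Let $T\subset\Rat_d$ be the set of maps that have this form and are not flexible Latt\`es maps, with marked point $a=0$. Each conjugacy class meets $T$ in at most $2d-2$ points. Latt\`es maps have no superattracting cycles, so our map lies in $T(K)$. All points of the cycle are rational iterated preimages of $0$, so their number is bounded.
\end{proof}

\end{document}
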